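\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newcommand{\M}{\mathcal{M}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbb{E}_{\rm WP}^g}
\newcommand{\Prob}{\mathrm{Prob}_{\rm WP}^g}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\arcsinh}{arcsinh}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{thm*}{\bf Theorem}
\newtheorem*{rem*}{Remark}

\title[Moments of determinants of Laplacians]{Moments of spectral determinants over moduli spaces for large genus}
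\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Selberg zeta function $Z_X(s)$, or equivalently the spectral determinant $\det(\Delta_X+s(s-1))$, of a Weil-Petersson random hyperbolic surface $X$ of genus $g$. We prove that as $g\to\infty$,
\begin{enumerate}
\item the average of every product $Z_X(s_1)\cdots Z_X(s_k)$ converges to an explicit limit in the whole range $\re s_j>\frac12$, and has an expansion in $1/g$ with exponentially small error;
\item for every $\beta>0$, the average of $\det(\Delta_X)^\beta$ is asymptotic to $C_\beta e^{4\pi\beta E(g-1)}$, with explicit constants $C_\beta$ and $E$.
\end{enumerate}
The first result is the analogue, in the genus aspect, of the moment form of the Lindel\"of hypothesis. We also treat complex powers and ratios.
\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a closed hyperbolic surface of genus $g\geq2$, and let $0=\lambda_0<\lambda_1\leq\cdots$ be the eigenvalues of its Laplacian $\Delta_X$. Write $\G(X)$ for the set of unoriented primitive closed geodesics and $\ell_\gamma$ for the length of $\gamma$. The \emph{Selberg zeta function} is the entire function given for $\re s>1$ by
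\[
Z_X(s)=\prod_{\gamma\in\G(X)}z_{\ell_\gamma}(s),\qquad z_\ell(s)=\prod_{m=0}^\infty\left(1-e^{-(s+m)\ell}\right)^2.
\]
It plays the role of the characteristic polynomial of $\Delta_X$. By D'Hoker-Phong \cite{DP86} and Sarnak \cite{Sar87}, the regularized determinants satisfy
\begin{equation}\label{e-det}
\det(\Delta_X+s(s-1))=Z_X(s)\phi(s)^{g-1},\qquad \det(\Delta_X)=Z_X'(1)e^{4\pi E(g-1)}.
\end{equation}
Here $E\approx0.0538$, and $\phi$ is independent of $X$, holomorphic and zero-free on $\re s>0$. Put
\[
\HH=\left\{s\in\C;\ \re s>\tfrac12\right\},\qquad \HH'=\HH\setminus\left(\tfrac12,1\right].
\]
The map $s\mapsto s(1-s)$ takes $\HH$ onto $\C\setminus[\frac14,\infty)$, the resolvent set of the hyperbolic plane. The function $Z_X$ has no zeros in $\HH'$. We define $\log Z_X$ and $Z_X^\alpha$ there by continuing the Euler product.

Let $\Prob$ and $\E$ be the Weil-Petersson probability and expectation on the moduli space $\M_g$. Naud \cite{Nau23} proved that $\frac1g\log Z_X'(1)\to0$ in probability. This was sharpened by He and Wu \cite{HW24}.

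\begin{thm*}[He-Wu]
There is $\delta\in(0,1)$ such that $\E\left[\,|\log Z_X'(1)|\,\right]=O(g^{1-\delta})$.
\end{thm*}

\noindent See \cite{GLN26} for locally convergent sequences of surfaces, and \cite{HoW26} for related averages of the Brownian loop measure. Much more is known about linear statistics of the spectrum. Their limiting fluctuations are studied in \cite{Rud23,RW23}. Their expectations have expansions in $1/g$ which imply $\lambda_1\to\frac14$ \cite{AM23,AM25,HMT25}, and He, Sun and Wu \cite{HSW26} have computed the first moment at the edge scale $g^{-2/3}$.

The determinant is the \emph{exponential} of a linear statistic. Its average could be dominated by events of probability $e^{-o(g)}$, which these results do not see. Inside the critical strip the Euler product also diverges. As far as we know, not even the boundedness of $\E[|Z_X(s)|^2]$ was known for $\frac12<\re s<1$. Our main result determines all moments, to exponential accuracy, everywhere to the right of the critical line.

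\begin{theorem}\label{mt1}
Let $\alpha_1,\dots,\alpha_k\in\C$ and $\kappa\geq0$. If $\kappa=0$, assume $\re\sum_j\alpha_j>0$. Let $\Omega=\prod_j\Omega_j$, where $\Omega_j=\HH$ if $\alpha_j$ is a positive integer and $\Omega_j=\HH'$ otherwise. Then there are holomorphic functions $a_0,a_1,\dots$ on $\Omega$ with the following property. For every compact $K\subset\Omega$ there is $B>0$ such that for all $\mathbf s\in K$, $g\geq2$ and $q\geq0$,
\[
\left|\E\left[\one_{\sys(X)\geq\kappa}\prod_{j=1}^kZ_X(s_j)^{\alpha_j}\right]-\sum_{i=0}^{q-1}\frac{a_i(\mathbf s)}{(2g-2)^i}\right|\leq\frac{B^{q+1}q!}{(2g-2)^q}.
\]
The leading term is $a_0(\mathbf s)=e^{I(\mathbf s)}\prod_j(s_j-1)^{\alpha_j}$, where
\[
I(\mathbf s)=\int_0^\infty\Big[\Big(\one_{\ell\geq\kappa}\prod_jz_\ell(s_j)^{\alpha_j}-1\Big)(\cosh\ell-1)+\sum_j\alpha_j\big(e^{(1-s_j)\ell}-e^{-\ell}\big)\Big]\frac{d\ell}{\ell}.
\]
\end{theorem}

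\noindent The main case is $\kappa=0$ and $\alpha_j=1$, where the average is over all of $\M_g$. Since $\overline{Z_X(s)}=Z_X(\bar s)$, it includes the moments $\E[|Z_X(s)|^{2k}]$. For the Riemann zeta function, the convergence of all such moments on all lines $\re s>\frac12$ is equivalent to the Lindel\"of hypothesis \cite[Theorem 13.2]{Tit86}. Taking $q$ to be a small multiple of $g$ makes the error $O(e^{-cg})$. The lower bound $\kappa$ on the systole is only needed for exponents that short geodesics can make divergent.

The limit has a probabilistic meaning. Let $\Pi$ be the Poisson process on $(0,\infty)$ with intensity
\[
d\nu(\ell)=\frac{\cosh\ell-1}{\ell}\,d\ell,
\]
which is the limiting length spectrum of Mirzakhani-Petri \cite{MP19}. Put $\Z(s)=\prod_{\ell\in\Pi}z_\ell(s)$ for $\re s>1$. For $\beta>0$ and $s\in\HH$, set
\[
C_\beta(s)=\exp\int_0^\infty\Big[\big(|z_\ell(s)|^\beta-1\big)(\cosh\ell-1)+\beta\re\big(e^{(1-s)\ell}-e^{-\ell}\big)\Big]\frac{d\ell}{\ell}.
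\]

\begin{theorem}\label{mt2}
Almost surely $\Z$ extends holomorphically to $\HH$, and its only zero there is a simple zero at $s=1$. As $g\to\infty$, $Z_X$ converges in law to $\Z$ for the topology of locally uniform convergence on $\HH$. For every $\beta>0$ and $s\in\HH$,
\[
\lim_{g\to\infty}\E\left[|Z_X(s)|^\beta\right]=|s-1|^\beta C_\beta(s),\qquad
\lim_{g\to\infty}\frac{\E\left[\det(\Delta_X)^\beta\right]}{e^{4\pi\beta E(g-1)}}=C_\beta(1).
\]
\end{theorem}

\noindent Limits of this type are known for sums of random permutation matrices \cite{CLZ22}. By Hurwitz's theorem, Theorem \ref{mt2} contains the theorem of Anantharaman-Monk that $\lambda_1\to\frac14$ in probability. Their result is not used in the proof.

For fixed $t\neq0$, expanding the integrand gives $C_\beta(\sigma+it)\asymp(2\sigma-1)^{-\beta^2/2}$ as $\sigma\downarrow\frac12$. So the half-plane $\HH$ cannot be enlarged. The exponent $\beta^2/2$ is the one that the Keating-Snaith philosophy \cite{KS00} predicts from the Gaussian orthogonal ensemble. We do not determine the growth of the moments on the critical line itself.

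The proof never estimates cancellation among long geodesics. For large $\re s$ we expand the Euler product and obtain an expansion with remainder $B^{q+1}q!\,g^{-q}$. On all of $\HH$ we prove only the crude bound $e^{o(g)}$. The main new point is that these two facts force the expansion to hold on all of $\HH$ (Proposition \ref{p-prop}).

That step interpolates in $1/g$, an idea from the polynomial method \cite{CGTV24,MPvH25,HMT25}, and then argues as in the classical theorems on separate analyticity. It needs exactly one factor $q!$ in the remainder, so the bound $(cq)^{cq}$ of Hide-Macera-Thomas \cite{HMT25} is not enough. We derive the required volume estimate from the recursions used by Mirzakhani-Zograf \cite{MZ15}. A related estimate, with coefficients that depend on $g$, is \cite[Proposition 2.3]{HSW26}. Grouping geodesics by subsurfaces comes from \cite{MP19,NWX23,WX22,AM23}. Grouping them by a large complementary subsurface appears in \cite{HSW26}.

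\subsection*{Notations.} We write $f_1\prec f_2$ for $|f_1|\leq Cf_2$, and $f_1\asymp f_2$ when this holds in both directions. The constants $C,c>0$ may change between lines and never depend on $g$, $X$ or the order $q$. For a vector $b$ with nonnegative entries, $|b|$ is their sum. Outside Subsections \ref{ss-vol} and \ref{ss-exp}, $N=2g-2$.

\subsection*{Plan of the paper.} Section \ref{s-pre} collects background and proves the estimates on volumes and rare events. Section \ref{s-mt2} deduces Theorem \ref{mt2} from Theorem \ref{mt1}, which is proved in Section \ref{s-mt1}.

\section{Preliminary}\label{s-pre}

\subsection{Determinants of Laplacians}
We have $\log z_\ell(s)=-2\sum_{r\geq1}\frac{e^{-rs\ell}}{r(1-e^{-r\ell})}$. Hence, locally uniformly for $\sigma=\re s>0$,
\begin{equation}\label{e-z}
\begin{aligned}
\log z_\ell(s)&=-\left(\tfrac{\pi^2}{3}+o(1)\right)\ell^{-1}&&(\ell\to0),\\
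\log z_\ell(s)&=-2e^{-s\ell}+O\big(e^{-2\sigma\ell}+e^{-(\sigma+1)\ell}\big)&&(\ell\to\infty).
\end{aligned}
\end{equation}
In particular the integrals $I(\mathbf s)$ and $\log C_\beta(s)$ converge locally uniformly. With $v=s(s-1)-2$, Hadamard factorization of the determinant in \eqref{e-det} gives
\begin{equation}\label{e-had}
Z_X(s)\phi(s)^{g-1}=e^{A_0+A_1v}\prod_{j\geq0}\left(1+\frac{v}{\lambda_j+2}\right)e^{-v/(\lambda_j+2)},
\end{equation}
where $A_0$ and $A_1$ depend on $X$.

We will also use the two-constants theorem, which follows by applying Hadamard's three circles theorem along chains of balls. Let $\Omega\subset\C^k$ be a domain, $U\Subset\Omega$ a nonempty open set and $K\subset\Omega$ a compact set. Then there are $\theta\in(0,1)$ and a compact set $K'\subset\Omega$ such that
\begin{equation}\label{e-two}
\sup_K|F|\leq\Big(\sup_U|F|\Big)^\theta\Big(\sup_{K'}|F|\Big)^{1-\theta}\quad\text{for all $F$ holomorphic on $\Omega$}.
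\end{equation}

\subsection{Counting geodesics}
Let $n_L(X)$ be the number of $\gamma\in\G(X)$ with $\ell_\gamma\leq L$. By \cite[Lemma 6.6.4]{Bus10} and the collar theorem, $n_L(X)\prec ge^L$. So the quantity
\[
\Theta(X)=\sum_{\gamma\in\G(X)}e^{-2\ell_\gamma}
\]
satisfies
\begin{equation}\label{e-theta}
\Theta(X)\prec|\chi(X)|,\qquad \Theta(X)\leq n_L(X)+Cge^{-L}.
\end{equation}
By doubling, the first bound also holds for compact surfaces with geodesic boundary, with the boundary curves included in $\G$. Let $J_L(X)\leq3g-3$ be the largest number of disjoint simple closed geodesics of length at most $L$.

\begin{lemma}\label{l-count}
For $L\geq2$ we have $n_L(X)\leq C_LJ_L(X)$, with $C_L$ depending only on $L$.
\end{lemma}

\begin{proof}
Fix a family $\gamma_1,\dots,\gamma_J$ realizing $J=J_L(X)$. The primitive geodesics of length at most $2\arcsinh1$ are simple and disjoint, so there are at most $J$ of them. Let $\gamma$ be any other member of $\G(X)$ with $\ell_\gamma\leq L$. It cannot go deep into a collar, so the injectivity radius along $\gamma$ is at least some $r_L>0$.

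Some point of $\gamma$ is the base of a loop of length at most $L$ freely homotopic to some $\gamma_i$. This is clear if $\gamma$ meets some $\gamma_i$. Otherwise take a simple subloop of $\gamma$. Its geodesic representative crosses no $\gamma_i$, so it is one of them by maximality.

In the annular cover of $\gamma_i$, the generating geodesic loop at distance $\rho$ from the core has length $t$ with $\sinh\frac t2=\sinh\frac{\ell_{\gamma_i}}2\cosh\rho$. Hence the points with $2r_L\leq t\leq L$ lie in two sets of diameter at most some $D_L$. It follows that there are at most $2J$ points of $X$, of injectivity radius at least $r_L$, such that every $\gamma$ as above passes within $D_L$ of one of them. Then $\gamma$ is freely homotopic to a loop of length at most $L+2D_L$ based at that point. By area comparison in the universal cover, each point carries a number of such loops bounded in terms of $L$.
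\end{proof}

\subsection{The Weil-Petersson model of random surfaces}
All moduli spaces carry their orbifold Weil-Petersson measures. We write $V_{g,n}(b)$ for the volume with boundary lengths $b\in\R_{\geq0}^n$, and $V_g=V_{g,0}$. Thus $V_{1,1}(b)=(b^2+4\pi^2)/48$.

Let $\M^\bullet_{m,n}(b)$ be the moduli space of possibly disconnected oriented hyperbolic surfaces $Y$ with $|\chi(Y)|=m$, with no closed component, and with $n$ labelled boundary geodesics of lengths $b$. Denote its volume by $\V_{m,n}(b)$, and put $\V_{m,n}=\V_{m,n}(0)$. We use the integration formula of \cite[Section 7]{Mir07a} in the following form, summed over topological types.

\begin{theorem}[Mirzakhani]\label{t-mif}
Let $\gamma$ run over ordered $j$-tuples of disjoint oriented simple closed geodesics on $X$. Label the boundary components of $X\setminus\gamma$ by the left and right sides of these curves. For nonnegative or integrable $F$,
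\[
\int_{\M_g}\sum_\gamma F(X\setminus\gamma)\,dX=\int_{\R_+^j}\int_{\M^\bullet_{N,2j}(t_1,t_1,\dots,t_j,t_j)}\one_{\rm conn}(Y)F(Y)\,dY\prod_{i=1}^jt_i\,dt_i,
\]
where $\one_{\rm conn}(Y)$ indicates that regluing $Y$ gives a connected surface.
\end{theorem}

\subsection{Bounds on Weil-Petersson volumes}\label{ss-vol}
In this subsection and the next, $N=2g-2+n\geq1$, and all implied constants are absolute. Put
\[
G_N=\Gamma\left(N-\tfrac12\right).
\]
For $d=(d_1,\dots,d_n)$ with $n\geq0$, let $u_N(d)=(4\pi^2)^{-N}[\tau_{d_1}\cdots\tau_{d_n}]_{g,n}$, with the intersection numbers normalized as in \cite[Section 2]{MZ15}. This is symmetric in $d$. It is zero if $N\not\equiv n\pmod2$, if $g$ or some $d_i$ is negative, or if $|d|>3g-3+n$. By \cite{Mir07b},
\begin{equation}\label{e-U}
U_N(b):=\frac{V_{g,n}(b)}{(4\pi^2)^N}=\sum_du_N(d)\prod_{i=1}^n\frac{(b_i/2)^{2d_i}}{(2d_i+1)!}.
\end{equation}
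We regard $u(d)$ and $U(b)$ as sequences in $N$, and write
\[
(Sa)_N=a_{N-1},\qquad (a*a')_N=\sum_{p+p'=N,\ p,p'\geq1}a_pa'_{p'}.
\]

We need three identities from \cite[Section 2]{MZ15}. The first is the difference of two instances of Mirzakhani's recursion (III). For $n\geq1$ and $N\geq2$,
\begin{equation}\label{e-R1}
\begin{aligned}
u(d)-u(d+e_1)=\sum_{l\geq0}\eta_l\,S\Big[&\sum_{j=2}^n(2d_j+1)\,u\big(d_1+d_j+l-1,(d_i)_{i\neq1,j}\big)\\
&+2\sum_{k_1+k_2=d_1+l-2}u(k_1,k_2,d_2,\dots,d_n)\\
&+2\sum_{k_1+k_2=d_1+l-2}\ \sum_{I\sqcup J=\{2,\dots,n\}}u(k_1,d_I)*u(k_2,d_J)\Big],
\end{aligned}
\end{equation}
where $0<\eta_l\prec4^{-l}$. The second is (Ia). For $n\geq4$,
\begin{equation}\label{e-R2}
u(1,0^{n-3})-u(0^n)=6\sum_{I\sqcup J=\{1,\dots,n-4\}}u(0^{|I|+2})*u(0^{|J|+2}).
\end{equation}
The third is (II):
\begin{equation}\label{e-R3}
Nu_N(d)=\sum_{l\geq1}\beta_l\,u_{N+1}(d,l),\qquad\beta_l=\frac{2(-1)^{l-1}l\,\pi^{2l}}{(2l+1)!},\qquad\sum_l\beta_l=1.
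\end{equation}

By \cite[Theorems 1.2 and 4.1]{MZ15}, for each fixed $d$ the ratio $u_N(d)/G_N$ has an asymptotic expansion to all orders in $1/N$, along $N\equiv n\pmod2$. Its limit $c_*>0$ does not depend on $d$.

Identities \eqref{e-R1} and \eqref{e-R2} give $u_N(d)\leq u_N(0^n)$, and $u_N(0^n)\leq u_N(0^{n-2})$ for $n\geq4$. (The case $N=1$ is checked directly.) So, uniformly in all parameters,
\begin{equation}\label{e-apr}
0\leq u_N(d)\prec G_N,\qquad V_{g,n}(b)\leq e^{|b|/2}V_{g,n}(0).
\end{equation}

\begin{lemma}\label{l-disc}
For $1\leq n\leq3m$ we have
\[
\V_{m,n}(b)\leq e^{|b|/2}(4\pi^2)^m\,m!\left(\frac{Cm}{n}\right)^nn^{n/3},
\]
and $\V_{m,n}=0$ for $n>3m$.
\end{lemma}

\begin{proof}
Suppose that there are $p$ components, with $n_i$ boundary curves and $|\chi|=m_i$. Then $m_i\geq m_i':=\max\{1,n_i-2\}$, which gives the last claim. Put $m'=\sum m_i'$. Multinomial coefficients increase with their entries, so
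\[
\prod m_i!\leq\frac{m!}{m'!}\prod m_i'!\leq\frac{m!}{m'!}\prod n_i!.
\]
By \eqref{e-apr}, an ordered list $(n_i,m_i)_{i\leq p}$ contributes to $(4\pi^2)^{-m}\V_{m,n}$ at most
\[
\frac{n!}{p!\prod n_i!}\,C^p\prod m_i!\leq C^n\,m!\,\frac{n!}{p!\,m'!}.
\]
Since $\frac23n\leq p+m'\leq2n$, we have $p!\,m'!\geq4^{-n}\lceil\frac23n\rceil!$. So the last fraction is at most $4^nn^{n/3}$. The number of lists is at most $2^n\sum_{i\leq n}\binom{3m}{i}\leq(6em/n)^n$.
\end{proof}

\subsection{Expansion of Weil-Petersson volumes}\label{ss-exp}
Let $a$ be a sequence supported on one parity class. For $q\geq0$, let $\|a\|_q\in[0,\infty]$ be the least $M$ for which there are $c_0,\dots,c_{q-1}$ with
\[
\Big|a_N-\sum_{j<q}c_jG_{N-j}\Big|\leq MG_{N-q}\quad\text{for all $N>q$ in that class}.
\]
When $\|a\|_q$ is finite, the numbers $c_j=c_j(a)$ are unique, independent of $q$ and linear in $a$, and $|c_j(a)|\leq\|a\|_j$. The triangle inequality holds for $\|\cdot\|_q$. It extends to series and integrals whenever the bounds of orders $0,\dots,q$ are summable. Also $\|S^ra\|_q\leq\|a\|_{q-r}$ for $r\leq q$.

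\begin{proposition}\label{p-vol}
There is an absolute constant $B$ such that for all $n,q\geq0$ and $b\in\R_{\geq0}^n$,
\[
\|U(b)\|_q\leq B^{q+1}q!\,e^{2n+2|b|}.
\]
Moreover $c_0(U(b))=c_*\prod_i\frac{\sinh(b_i/2)}{b_i/2}$.
\end{proposition}

\begin{proof}
Put $D=D(d)=n+|d|+1$, and define
\[
w_q(d)=2^D(D+2q)^q,\qquad m_q=\sup_d\frac{\|u(d)\|_q}{w_q(d)},\qquad\mu_q=\sum_{r=1}^q2^rm_{q-r}.
\]
By \eqref{e-apr}, $0<m_0<\infty$. We will show that $m_q$ grows at most geometrically. Note that if $D(d')\leq D+l$ and $0\leq r\leq q$, then
\begin{equation}\label{e-w}
w_{q-r}(d')\leq(2\sqrt e)^l\,2^D(D+2q)^{q-r},
\end{equation}
and that $2\sqrt e<4$. Let $q\geq1$, and assume inductively that $m_0,\dots,m_{q-1}$ are finite.

\smallskip
\noindent\underline{Step 1: convolutions.} Let $0\leq a_p,a'_p\prec G_p$, with $a_0=a_0'=0$, and let $i\in\{0,1\}$. We claim that
\begin{equation}\label{e-conv}
\|S^i(a*a')\|_q\prec q!+\sum_{r=1}^q\big(a_{r-i}\|a'\|_{q-r}+a'_{r-i}\|a\|_{q-r}\big).
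\end{equation}
In the sum over $p+p'=N-i$, the terms with $p\leq q-i$ and the terms with $p'\leq q-i$ give the sum over $r$. It remains to bound the terms that were omitted or counted twice. We use the log-convexity of $\Gamma$. At most $N-2q$ terms have $p,p'>q-i$, and each is $\prec G_{q+1}G_{N-q-1}$. At most $q$ terms have $p,p'\leq q-i$, and each is $\prec G_qG_{N-q}$. Both totals are $\prec q!\,G_{N-q}$.

\smallskip
\noindent\underline{Step 2: differences.} Put $\tilde w=D\,2^D(D+2q)^{q-1}$. We claim that
\begin{equation}\label{e-diff}
\|u(d)-u(d+e_1)\|_q\prec\mu_q\tilde w.
\end{equation}
Every index $d'$ in the $l$-th bracket of \eqref{e-R1} has $D(d')\leq D+l$. The coefficients in the first two lines add up to $O(D+l)$. By \eqref{e-w}, these two lines contribute $\prec\eta_l(1+l)(2\sqrt e)^lm_{q-1}\tilde w$.

To the third line apply \eqref{e-conv} with $i=1$. The factor $u_{r-1}(k_1,d_I)$ vanishes unless $|I|\leq r$ and $k_1<2r$. It is $\prec(r-1)!$. For $r\leq q$,
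\begin{equation}\label{e-sub}
(r-1)!\sum_{j\leq r}\binom nj\leq(r+1)D(D+2q)^{r-1}.
\end{equation}
So the terms of index $r$ contribute $\prec\eta_lr^2(2\sqrt e)^lm_{q-r}\tilde w$. The terms $q!$ in \eqref{e-conv} contribute $\prec\eta_l2^n(D+l)q!\leq\eta_l(1+l)\tilde w$. Summing over $r$ and $l$ proves \eqref{e-diff}.

The same bound, with $D=n+1$, holds for the left side of \eqref{e-R2}. Indeed, use \eqref{e-conv} with $i=0$ and \eqref{e-sub}, noting that $u_r(0^{|I|+2})\prec(r-1)!$ vanishes unless $|I|\leq r$.

Let $y=u(0,0)$. If $n\geq2$ is even, we pass from $d$ to $0^n$ by unit steps, and then from $0^j$ to $0^{j-2}$ through $(1,0^{j-3})$. The bounds for these steps decrease geometrically, so
\begin{equation}\label{e-path}
\|u(d)-y\|_q\prec\mu_q\,D\,2^D(D+2q)^{q-1}\qquad(n\geq2\text{ even}).
\end{equation}

\smallskip
\noindent\underline{Step 3: the other values of $n$.} Suppose $Na_N=a'_{N+1}$ and $\|a'\|_q<\infty$. Define $c_j$ by $c_{-1}=0$ and $c_j+(j-\frac12)c_{j-1}=c_j(a')$. Since $NG_{N-j}=G_{N+1-j}+(j+\frac12)G_{N-j}$, we have
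\[
N\Big|a_N-\sum_{j<q}c_jG_{N-j}\Big|\leq\big(\|a'\|_q+q|c_{q-1}|\big)G_{N+1-q}.
\]
Hence $\|a\|_q\leq\|a'\|_q+q\|a\|_{q-1}$. Apply this to \eqref{e-R3}, first for odd $n$ and then for $n=0$. Using \eqref{e-w}, \eqref{e-path} and $qw_{q-1}\leq w_q$, we get
\begin{equation}\label{e-mq}
m_q\prec(2q)^{-q}\|y\|_q+\mu_q.
\end{equation}
Since $y_N/G_N$ has an expansion to all orders, $\|y\|_q$ is finite. So $m_q$ is finite, and by induction this holds for all $q$.

\smallskip
\noindent\underline{Step 4: the sequence $y$.} Write $(\mathcal Da)_N=N(N+1)a_N-a_{N+2}$. Applying \eqref{e-R3} twice gives
\[
(\mathcal Dy)_N=y'_{N+2},\qquad y'=\sum_{l,l'}\beta_l\beta_{l'}\big(u(0,0,l,l')-y\big).
\]
By \eqref{e-path} at order $q+1$, we have $\|y'\|_{q+1}\prec(2q)^q\mu_{q+1}$.

Let $\rho_N=y_N-\sum_{j<q}c_j(y)G_{N-j}$. A direct computation gives
\[
\mathcal DG_{N-j}=(2j+1)G_{N+1-j}+\left(j+\tfrac12\right)\left(j+\tfrac32\right)G_{N-j}.
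\]
Thus, for $N>q$, $(\mathcal D\rho)_N$ is a fixed linear combination of $G_{N+2},\dots,G_{N+2-q}$, plus an error of size at most $MG_{N+1-q}$, where
\[
M=\|y'\|_{q+1}+q^2\|y\|_{q-1}.
\]
The linear combination vanishes, because $\rho_N=O_q(G_{N-q})$ and $y$ has an expansion to all orders, so that $(\mathcal D\rho)_N=O_q(G_{N+1-q})$. Now
\[
\frac{\rho_N}{\Gamma(N)}-\frac{\rho_{N+2}}{\Gamma(N+2)}=\frac{(\mathcal D\rho)_N}{\Gamma(N+2)},\qquad
\sum_{p\geq N}\frac{G_{p+1-q}}{\Gamma(p+2)}=\frac{G_{N+1-q}}{(q+\frac12)\Gamma(N+1)},
\]
where the second sum telescopes. Summing the first identity to infinity gives $|\rho_N|\leq\frac MqG_{N-q}$. Therefore
\[
(2q)^{-q}\|y\|_q\prec\frac{\mu_{q+1}}q+m_{q-1}.
\]

Since $\mu_{q+1}=2(m_q+\mu_q)$, \eqref{e-mq} now yields $m_q\leq C(m_q/q+\mu_q)$. For $q\geq2C$ this gives $m_q\prec\mu_q$, and hence $\mu_{q+1}\prec\mu_q$. So $m_q\leq C^{q+1}$ for all $q$. Finally $w_q(d)\leq(2e)^De^{2q}q!$, and summing in \eqref{e-U} proves both assertions.
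\end{proof}

\subsection{Two rare events}
Let $\mathcal E_\eps\subset\M_g$ be the set of surfaces that can be divided, by a multicurve of total length at most $\eps N/4$, into two possibly disconnected parts with $|\chi|\geq\eps N$ each. The second estimate below is a variant of Mirzakhani's bound for the Cheeger constant \cite{Mir13}.

\begin{proposition}\label{p-rare}
Fix $\lambda>0$ and $\eps\in(0,\frac13]$. Then $\E[e^{\lambda\Theta}]\leq e^{o(g)}$ and $\Prob(\mathcal E_\eps)\prec e^{-cg}$.
\end{proposition}

\begin{proof}
We use $V_g\geq c(4\pi^2)^NN!\,N^{-3/2}$. Fix $L\geq2$ and $\delta\in(0,1)$, and let $j=\lceil\delta N\rceil$. By Theorem \ref{t-mif} and Lemma \ref{l-disc},
\[
\Prob(J_L\geq j)\leq\frac{(L^2e^L)^j\,\V_{N,2j}}{j!\,V_g}\leq C_{L,\delta}^N\,j^{-j/3}.
\]
This decays faster than any exponential in $N$. Since $J_L\leq3g-3$, it follows that $\E[e^{\lambda'J_L}]\leq e^{o(g)}$ for all fixed $L$ and $\lambda'$. By \eqref{e-theta} and Lemma \ref{l-count}, $\Theta\leq C_LJ_L+Cge^{-L}$. Letting $L\to\infty$ proves the first claim.

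For the second, put $R=\eps N/4$, and note that $\int_{|b|\leq R}\prod_{i=1}^nb_i\,db_i=\frac{R^{2n}}{(2n)!}\leq e^R$. Theorem \ref{t-mif} and Lemma \ref{l-disc} give
\[
\Prob(\mathcal E_\eps)\leq\frac{e^{2R}}{V_g}\sum_{\eps N\leq m\leq N/2}\sum_n\frac{\V_{m,n}\V_{N-m,n}}{n!}
\prec N^{5/2}e^{\eps N/2}\,2^{-\eps N}\sum_n\frac{(CN^2)^n}{(n!)^{7/3}}.
\]
Here we used $\binom Nm\geq2^m$. The last sum is $e^{O(N^{6/7})}$, and $\log2>\frac12$.
\end{proof}

\section{Proof of Theorem \ref{mt2}}\label{s-mt2}
In this section we take Theorem \ref{mt1} for granted. We will use the identity
\begin{equation}\label{e-fru}
\int_0^\infty\big(e^{(1-s)\ell}-e^{-\ell}\big)\frac{d\ell}\ell=-\log(s-1)\qquad(\re s>1).
\end{equation}

\begin{proof}[Proof of Theorem \ref{mt2}]
Put
\[
W_L(s)=\sum_{\ell\in\Pi,\ \ell\leq L}\log z_\ell(s)+\int_0^L\big(e^{(1-s)\ell}-e^{-\ell}\big)\frac{d\ell}\ell.
\]
This is the sum of the three terms
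\[
\sum_{\ell\in\Pi,\ \ell\leq L}\big(\log z_\ell(s)+2e^{-s\ell}\big),\quad-2\int_0^Le^{-s\ell}\,d(\Pi-\nu),\quad\int_0^L\big(2e^{-s\ell}-e^{-\ell}-e^{-(s+1)\ell}\big)\frac{d\ell}\ell.
\]
As $L\to\infty$, the first and third converge almost surely and locally uniformly on $\HH$, by \eqref{e-z}. The second is an $L^2$-bounded martingale in the Bergman space of any disc compactly contained in $\HH$, so it does too. Let $W=\lim W_L$. By \eqref{e-fru}, $\Z(s)=(s-1)e^{W(s)}$ for $\re s>1$. This proves the first assertion.

The exponential formula for Poisson processes gives $\mathbb E[e^{\beta\re W_L(s)}]\to C_\beta(s)$. As this holds for every $\beta>0$, we have uniform integrability, and so $\mathbb E[e^{\beta\re W(s)}]=C_\beta(s)$.

Apply Theorem \ref{mt1} with $\kappa=0$ at the points $(s,\bar s)$, with both exponents equal to a positive integer $p$. It shows that $\E[|Z_X(s)|^{2p}]$ is locally bounded on $\HH$, uniformly in $g$. By subharmonicity,
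\begin{equation}\label{e-sup}
\sup_g\E\Big[\sup_K|Z_X|^{2p}\Big]<\infty\quad\text{for every compact }K\subset\HH.
\end{equation}
By Montel's theorem the laws of $Z_X$ are tight.

For real $s_j>1$ the values $Z_X(s_j)$ lie in $[0,1]$. By Theorem \ref{mt1} and \eqref{e-fru}, their joint moments converge to those of the values $\Z(s_j)$. Hence their joint law converges. A holomorphic function on $\HH$ is determined by its values at the rationals in $(1,\infty)$, so every subsequential limit of $Z_X$ has the law of $\Z$.

Finally, \eqref{e-sup} and Cauchy's estimate make $|Z_X(s)|^\beta$ and $Z_X'(1)^\beta$ uniformly integrable. Since $\Z'(1)=e^{W(1)}$, the two limits follow from \eqref{e-det}.
\end{proof}

\section{Proof of Theorem \ref{mt1}}\label{s-mt1}
Fix $\alpha_j$, $\kappa$ and $\Omega$ as in the theorem, and set
\[
\Phi_X(\mathbf s)=\one_{\sys(X)\geq\kappa}\prod_jZ_X(s_j)^{\alpha_j}.
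\]
We say that a sequence $F_N$, $N=2,4,6,\dots$, has a \emph{Gevrey expansion with constant $B$} if there are numbers $a_i$ such that
\[
\Big|F_N-\sum_{i<q}a_iN^{-i}\Big|\leq B^{q+1}q!\,N^{-q}\quad\text{for all $N$ and all $q\geq0$}.
\]
Then the $a_i$ are unique and $|a_i|\leq B^{i+1}i!$.

\subsection{Analytic continuation of Gevrey expansions}
For $h\geq1$ and $q\geq1$, let $\D_q=\{x\in\C;\ |x|\leq\frac1{hq}\}$.

\begin{lemma}\label{l-crit}
Let $P_0=0$, and let $P_q$ be holomorphic near $\D_q$ for $q\geq1$. Suppose that for all $q\geq0$,
\begin{equation}\label{e-crit}
\sup_{\D_{q+1}}|P_{q+1}-P_q|\leq C2^{-q},\qquad\max_{hq\leq N<h(q+1)}|F_N-P_q(1/N)|\leq C2^{-q}.
\end{equation}
Then $F_N$ has a Gevrey expansion with constant depending only on $C$ and $h$. Its coefficients are the limits of the Taylor coefficients of $P_q$ at $0$.
\end{lemma}

\begin{proof}
Let $Q_r=P_{r+1}-P_r$ and $h_r=h(r+1)$. The $i$-th Taylor coefficient of $Q_r$ is at most $C2^{-r}h_r^i$. Let $a_i$ be the sum of these coefficients over $r$.

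Fix $p\geq0$, and let $\widehat Q_r$ be the Taylor polynomial of $Q_r$ of degree less than $p$. Put $x=1/N$ and $q=\lfloor N/h\rfloor$. For $r<q$ we have $h_rx\leq1$, and the Schwarz lemma gives
\[
|Q_r(x)-\widehat Q_r(x)|\leq(p+1)C2^{-r}(h_rx)^p.
\]
For $r\geq q$ we have $h_rx>1$, so $|\widehat Q_r(x)|\leq pC2^{-r}(h_rx)^p$. Likewise $|F_N-P_q(x)|\leq C2^{-q}(h_qx)^p$. Adding these bounds,
\[
\Big|F_N-\sum_{i<p}a_ix^i\Big|\leq(p+2)C(hx)^p\sum_{r\geq0}2^{-r}(r+1)^p\leq B^{p+1}p!\,x^p.\qedhere
\]
\end{proof}

\begin{proposition}\label{p-prop}
Let $F_N$ be holomorphic functions on a domain $\Omega\subset\C^k$. Assume that
\begin{enumerate}
\item $\sup_K|F_N|\leq e^{o(N)}$ for every compact $K\subset\Omega$;
\item on some nonempty open set $U\Subset\Omega$, $F_N$ has a Gevrey expansion with a uniform constant $B$.
\end{enumerate}
Then $F_N$ has a Gevrey expansion at every point of $\Omega$, with a constant that is uniform on compact sets. The coefficients are holomorphic on $\Omega$.
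\end{proposition}

\begin{proof}
Fix a compact set $K$, and take $\theta$ and $K'$ from \eqref{e-two}. Let $h$ be an even integer, to be chosen. For $q\geq1$ let $P_q(x;\mathbf s)$ be the polynomial in $x$ of degree less than $q$ such that
\[
P_q(1/N;\mathbf s)=F_N(\mathbf s)\quad\text{for }N=h(q+i),\ 0\leq i<q.
\]
It is holomorphic in $\mathbf s$. The nodes $x_i=\frac1{h(q+i)}$ satisfy $|x_i-x_j|\geq\frac{|i-j|}{4hq^2}$, and $|x-x_j|\leq\frac2{hq}$ for $x\in\D_q$. So on $\D_q$ the absolute values of the Lagrange basis polynomials add up to at most
\[
\sum_{i<q}\frac{(8q)^{q-1}}{i!\,(q-1-i)!}=\frac{(16q)^{q-1}}{(q-1)!}\leq\Lambda^q,\qquad\Lambda=16e.
\]
The point is that $\Lambda$ does not depend on $h$.

For $\mathbf s\in U$ let $\widehat P_q(x)=\sum_{i<q}a_i(\mathbf s)x^i$. By (2), $|F_N-\widehat P_q(1/N)|\leq B(B/h)^q$ for $N\geq hq$. Since $P_q-\widehat P_q$ interpolates these errors, $|P_q-\widehat P_q|\leq B(\Lambda B/h)^q$ on $\D_q$. Also $|\widehat P_{q+1}-\widehat P_q|\leq B(B/h)^q$ on $\D_{q+1}$. So if $h\geq\Lambda B$, both quantities in \eqref{e-crit} are at most
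\[
3B(\Lambda B/h)^q\qquad\text{for }\mathbf s\in U.
\]
By (1), $|F_N|\leq C_h2^{N/(2h)}$ on $K'$. Only indices $N<2h(q+1)$ occur in \eqref{e-crit}, so both quantities are at most
\[
C_h'(2\Lambda)^q\qquad\text{for }\mathbf s\in K'.
\]
Choose $h\geq\Lambda B$ so large that $(\Lambda B/h)^\theta(2\Lambda)^{1-\theta}\leq\frac12$. Apply \eqref{e-two} in the variable $\mathbf s$ to $(P_{q+1}-P_q)(x;\cdot)$ and to $F_N-P_q(1/N;\cdot)$. This shows that \eqref{e-crit} holds uniformly on $K$, and Lemma \ref{l-crit} applies. The coefficients are uniform limits on $K$ of holomorphic functions, and they do not depend on $K$ by uniqueness.
\end{proof}

We now check the two hypotheses for $F_N=\E[\Phi_X]$.

\subsection{Estimate near the critical line}

\begin{proposition}\label{p-crude}
For every compact $K\subset\Omega$ and $\delta>0$ there is $C$ such that
\[
\sup_K|\Phi_X|\leq e^{\delta g+C\Theta(X)}\quad\text{for all $g$ and all $X\in\M_g$}.
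\]
Consequently $\E[\Phi_X]$ is holomorphic on $\Omega$, and $\sup_K|\E[\Phi_X]|\leq e^{o(g)}$.
\end{proposition}

\begin{proof}
Put
\[
T=g+\sum_{\ell_\gamma\leq1}\frac1{\ell_\gamma},\qquad\xi(s)=\log Z_X(s)-\sum_{\ell_\gamma\leq1}\log z_{\ell_\gamma}(s).
\]
The function $\xi$ is holomorphic on $\HH'$, and $\re\xi$ is subharmonic on $\HH$.

By \eqref{e-z} and $n_L\prec ge^L$, we have $\log Z_X(s)\prec T$ for $|s-2|\leq\frac14$. Take logarithms in \eqref{e-had}, and apply Cauchy's estimates to the derivatives of order at most two at $v=0$. This gives
\[
|A_0|+|A_1|+\sum_j(\lambda_j+2)^{-2}\prec T.
\]
We have $|(1+x)e^{-x}|\leq e^{|x|^2/2}$ for all $x\in\C$. On compact subsets of $\HH'$, the logarithm of the $j$-th factor in \eqref{e-had} is $O((\lambda_j+2)^{-2})$. Hence
\begin{equation}\label{e-xi}
\re\xi\leq CT\ \text{on compact subsets of }\HH,\qquad|\xi|\leq CT\ \text{on compact subsets of }\HH'.
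\end{equation}

On the disc $|s-3|<\frac12$, the Euler product gives $\xi\prec\Theta$. By \eqref{e-two}, on any compact subset of $\HH'$ and for any $\delta>0$,
\begin{equation}\label{e-xi2}
|\xi|\prec\Theta^\theta T^{1-\theta},\qquad\text{and so}\qquad|\xi|\leq\delta T+C_\delta\Theta.
\end{equation}
The bound $\re\xi\leq\delta T+C_\delta\Theta$ also holds on compact subsets of $\HH$. To see this, average $\re\xi$ over a disc of fixed radius around the given point. Use \eqref{e-xi} on the part within distance $\rho$ of the real axis, which has area $O(\rho)$, and \eqref{e-xi2} on the rest. Then take $\rho$ small.

Since $\alpha_j>0$ whenever $\Omega_j=\HH$, we obtain on $K$
\[
\log\Big|\prod_jZ_X(s_j)^{\alpha_j}\Big|\leq\delta T+C_\delta\Theta+\sum_{\ell_\gamma\leq1}\re\sum_j\alpha_j\log z_{\ell_\gamma}(s_j).
\]
If $\kappa>0$ and $\sys(X)\geq\kappa$, then $T-g$ and the last sum are both $O(\Theta)$. If $\kappa=0$, then $\re\sum\alpha_j>0$, and by \eqref{e-z} each term of the last sum is at most $C-c/\ell_\gamma$. We may assume $\delta\leq c$, and then these terms absorb $\delta(T-g)$. This proves the pointwise bound. The consequences follow from \eqref{e-theta} and Proposition \ref{p-rare}.
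\end{proof}

\subsection{Expansion far from the critical line}

\begin{proposition}\label{p-far}
Let $f:(0,\infty)\to\C$ be measurable, with $|f(\ell)|\leq Me^{-10\ell}$. Then
\[
\E\Big[\prod_{\gamma\in\G(X)}\big(1+f(\ell_\gamma)\big)\Big]
\]
has a Gevrey expansion, with constant depending only on $M$ and leading term $\exp\int f\,d\nu$.
\end{proposition}

Constants in this subsection depend only on $M$. For a finite set $A\subset\G(X)$ write
\[
f_A=\prod_{\gamma\in A}f(\ell_\gamma),\qquad\ell(A)=\sum_{\gamma\in A}\ell_\gamma.
\]
The product equals $\sum_Af_A$, and $\sum_A|f_A|\leq e^{M\Theta}$.

The components of $X\setminus\bigcup A$ have convex, piecewise geodesic boundary, of total length $2\ell(A)$. A component that is neither a disc nor an annulus contains a unique homotopy equivalent open subsurface bounded by simple closed geodesics. We call such a subsurface a \emph{core} of $A$. The only core of $A=\emptyset$ is $X$.

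Outside the cores, the components consist of discs and of annuli lying between a boundary curve and its geodesic representative. By the isoperimetric inequality, each of these has area at most the length of that boundary curve; compare \cite[Proposition 7]{WX22}. Thus
\begin{equation}\label{e-iso}
\text{the boundary length of the cores and the area outside them are both}\leq2\ell(A).
\end{equation}

Let $\eps\in(0,\frac13]$ be a small constant, fixed below. Call $A$ \emph{good} if it has a core $P$ with $|\chi(P)|\geq(1-\eps)N$. Such a core is unique. We split
\[
T_N(f):=\frac1{(4\pi^2)^N}\int_{\M_g}\sum_Af_A\,dX=\underbrace{\frac1{(4\pi^2)^N}\int_{\M_g}\sum_{A\text{ good}}f_A\,dX}_{\rm I}+\underbrace{\frac1{(4\pi^2)^N}\int_{\M_g}\sum_{A\text{ not good}}f_A\,dX}_{\rm II}.
\]

\subsubsection{Estimate of {\rm(I)}}
Let $P\subset X$ be a connected open subsurface bounded by simple closed geodesics. Suppose that $j$ of these have $P$ on both sides. Let $Y$ be the complement of $P$ and of these $j$ curves. It is a compact surface with geodesic boundary, possibly empty or disconnected.

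Say that a finite set $A'\subset\G(Y)$ \emph{guards} $Y$ if each boundary geodesic of $Y$ either belongs to $A'$ or lies in a component of $Y\setminus\bigcup A'$ that is a half-open annulus. Then $P$ is a core of $A$ exactly when $A$ consists of the $j$ two-sided curves together with a set that guards $Y$. Define
\[
\psi(Y)=\sum_{A'\text{ guards }Y}f_{A'},\qquad\psi(\emptyset)=1.
\]
This depends only on $Y$. A guarding set satisfies $\ell(\partial Y)\leq2\ell(A')$. So by \eqref{e-theta},
\begin{equation}\label{e-psi}
|\psi(Y)|\leq e^{-4\ell(\partial Y)}\prod_{\gamma\in\G(Y)}\big(1+|f(\ell_\gamma)|e^{8\ell_\gamma}\big)\leq e^{-4\ell(\partial Y)}C^{|\chi(Y)|}.
\end{equation}

We sum over $P$ by Theorem \ref{t-mif}. The $n$ boundary curves of $Y$ can be ordered in $n!$ ways, and we orient them with $Y$ on the left. The two-sided curves can be ordered and oriented in $2^jj!$ ways. Every gluing is connected, because $P$ is connected and $Y$ has no closed component. Hence
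\begin{equation}\label{e-I}
{\rm I}=\sum_{0\leq m\leq\eps N}\int U_{N-m}\,d\omega_m.
\end{equation}
Here $\omega_m$ is the complex measure on $\bigsqcup_{n'\geq0}\R_+^{n'}$ given by
\[
\begin{aligned}
\int F\,d\omega_m=\frac1{(4\pi^2)^m}\sum_{n,j\geq0}\frac1{n!\,2^jj!}\int_{\R_+^{n+j}}&F(b,t_1,t_1,\dots,t_j,t_j)\Big(\int_{\M^\bullet_{m,n}(b)}\psi(Y)\,dY\Big)\\
&\times\prod_{i=1}^nb_i\,db_i\prod_{i=1}^jf(t_i)\,t_i\,dt_i.
\end{aligned}
\]
For $m=0$, only $n=0$ and $Y=\emptyset$ occur. The measure $\omega_m$ does not depend on $g$ or $\eps$.

We bound $\omega_m$ against the weight in Proposition \ref{p-vol}. The sum over $j$ contributes at most $\exp\int|f(t)|e^{4+4t}t\,dt\prec1$. By \eqref{e-psi} and Lemma \ref{l-disc}, writing $b'\in\R_+^{n'}$ for the variable,
\begin{equation}\label{e-om}
\int e^{2n'+2|b'|}\,d|\omega_m|\leq C^{m+1}m!\sum_{n\geq0}\frac{(Cm)^n}{n!}\leq C_1^{m+1}m!.
\end{equation}
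Now fix $\eps$ so small that, for $m\leq\eps N$, each of the numbers $C_1^mm!\,G_{N-m}$ is at most half of the preceding one.

Let $1\leq q\leq\eps N$. In \eqref{e-I}, expand $U_{N-m}$ to order $q-m$ if $m<q$, and use the bound of order $0$ if $m\geq q$. By Proposition \ref{p-vol} and \eqref{e-om},
\begin{equation}\label{e-I2}
\Big|{\rm I}-\sum_{i<q}c_i(f)G_{N-i}\Big|\leq C^{q+1}q!\,G_{N-q},
\end{equation}
where
\[
c_i(f)=\sum_{m\leq i}\int c_{i-m}(U(b'))\,d\omega_m(b'),\qquad|c_i(f)|\leq C^{i+1}i!.
\]
The leading coefficient is
\begin{equation}\label{e-lead}
c_0(f)=c_*\sum_{j\geq0}\frac1{2^jj!}\left(\int_0^\infty f(t)\frac{4\sinh^2(t/2)}{t}\,dt\right)^j=c_*\exp\int f\,d\nu.
\end{equation}

\subsubsection{Estimate of {\rm(II)}}
The sets with $\ell(A)>\eps N/8$ contribute to $\sum_A|f_A|$ at most
\[
e^{-\eps N/8}\prod_\gamma\big(1+|f(\ell_\gamma)|e^{\ell_\gamma}\big)\leq e^{-\eps N/8}e^{M\Theta}.
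\]

Suppose instead that $\ell(A)\leq\eps N/8$ and $A$ is not good. Cut $X$ along the boundaries of all cores. By \eqref{e-iso} the cut has length at most $\eps N/4$, and every piece has $|\chi|<(1-\eps)N$. The pieces can be divided into two groups with $|\chi|\geq\eps N$ each. Indeed, if some piece has $|\chi|\geq\eps N$, take it as one group. Otherwise add pieces one at a time until the total reaches $\eps N$. Thus $X\in\mathcal E_\eps$.

By Cauchy-Schwarz and Proposition \ref{p-rare},
\[
|{\rm II}|\prec G_N\,\E\Big[\big(e^{-\eps N/8}+\one_{\mathcal E_\eps}\big)e^{M\Theta}\Big]\prec e^{-cN}G_N.
\]
Since $G_N\leq N^qG_{N-q}$ and $e^{-cN}N^q\leq c^{-q}q!$, the estimate \eqref{e-I2} remains true with $T_N(f)$ in place of ${\rm I}$.

\begin{proof}[Proof of Proposition \ref{p-far}]
The expectation equals $T_N(f)/T_N(0)$. Put
\[
R_q^f(x)=\sum_{i<q}c_i(f)\prod_{r=1}^i\frac{x}{1-(r+\frac12)x},\quad\text{so that}\quad R_q^f(1/N)=\sum_{i<q}c_i(f)\frac{G_{N-i}}{G_N}.
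\]
For $h\geq2$, the $i$-th term is holomorphic near $\D_q$ and bounded there by $C(2C/h)^i$. Take $h\geq1/\eps$ large. Then for all $q\geq1$, on $\D_q$,
\[
R_q^f\prec1,\qquad|R_q^0|\geq\tfrac12c_*.
\]
Moreover $R_{q+1}^f-R_q^f\prec2^{-q}$ on $\D_{q+1}$. By the estimates of (I) and (II),
\[
T_N(f)/G_N-R_q^f(1/N)\prec2^{-q}\qquad(N\geq hq).
\]
The same bounds hold for $f=0$, and $T_N(0)/G_N\asymp1$. For $N<h$ the expectation is bounded, by \eqref{e-theta}. Hence $P_q=R_q^f/R_q^0$ satisfies \eqref{e-crit}. Lemma \ref{l-crit} and \eqref{e-lead} finish the proof.
\end{proof}

\subsection{The endgame}

\begin{proof}[Proof of Theorem \ref{mt1}]
Let $U\subset\Omega$ be the polydisc $\{|s_j-12|<1,\ 1\leq j\leq k\}$. For $\mathbf s\in U$,
\[
\Phi_X(\mathbf s)=\prod_{\gamma\in\G(X)}\big(1+f_{\mathbf s}(\ell_\gamma)\big),\qquad f_{\mathbf s}(\ell)=\one_{\ell\geq\kappa}\prod_jz_\ell(s_j)^{\alpha_j}-1.
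\]
By \eqref{e-z} and the assumption on $\kappa$ and the $\alpha_j$, we have $|f_{\mathbf s}(\ell)|\leq Me^{-10\ell}$ uniformly on $U$. So Proposition \ref{p-far} gives hypothesis (2) of Proposition \ref{p-prop} for $F_N=\E[\Phi_X]$. Proposition \ref{p-crude} gives hypothesis (1). Since $\Omega$ is connected, the expansion holds locally uniformly on $\Omega$, with holomorphic coefficients.

On $U$ the leading term is $\exp\int f_{\mathbf s}\,d\nu$. By \eqref{e-fru} this equals $e^{I(\mathbf s)}\prod_j(s_j-1)^{\alpha_j}$. That expression and $a_0$ are both holomorphic on $\Omega$, so they agree everywhere.
\end{proof}

\end{document}
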